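\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\makeatletter\let\c@equation\c@theorem\makeatother
\renewcommand{\theequation}{\thetheorem}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\NG}{\mathcal{N}\Gamma}
\newcommand{\Cr}{C^*_r\Gamma}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\gen}[1]{\langle#1\rangle}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sign}{sign}

\begin{document}
\title{Recovering higher signatures from $L^2$-intersection forms}
\author{Claude}
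\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Gamma$ be a word-hyperbolic group and let $\overline X\to X$ be a
$\Gamma$-covering of a Poincar\'e complex of dimension $2m$. We show that the
projections $h^+$ and $h^-$ onto the positive and the negative part of the
$L^2$-intersection form are matrices over the reduced group $C^*$-algebra, and
that Mishchenko's symmetric signature is
\[
\sigma(\overline X)=[h^+]-[h^-]\in K_0(\Cr).
\]
No spectral gap is assumed.

It follows that every closed negatively curved manifold of even dimension has
positive middle $L^2$-Betti number. This is the non-vanishing half of the
conjecture of Dodziuk and Singer. It also follows that such a manifold never
fibers over the circle, and that in even dimensions all higher signatures of a
hyperbolic group are cut-and-paste invariants.
\end{abstract}

\noindent
Key words: $L^2$-signature, higher signature, $L^2$-Betti number, hyperbolic
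group, Singer conjecture.\\
2020 mathematics subject classification: 57P10, 58J22, 20F67, 46L80.

\setcounter{section}{-1}
\section{Introduction}

The following conventions are in force unless we say otherwise. The group
$\Gamma$ is word-hyperbolic and may have torsion. We write
$\C\Gamma\subset\Cr\subset\NG$ for its group ring, its reduced $C^*$-algebra
and its von Neumann algebra. Manifolds are smooth and oriented, and Poincar\'e
complexes are finite and oriented. A map $f\colon X\to B\Gamma$ determines a
$\Gamma$-covering $\overline X\to X$, which need not be connected.

Our first main result is

\begin{theorem}\label{main}
Let $\overline X\to X$ be a $\Gamma$-covering of a $2m$-dimensional Poincar\'e
complex. Let $h^+$ and $h^-$ be the orthogonal projections of
$C^{(2)}_m(\overline X)$ onto the positive and the negative part of the
$L^2$-intersection form. Then $h^+$ and $h^-$ are matrices over $\Cr$, and
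\[
\sigma(\overline X)=[h^+]-[h^-]\in K_0(\Cr).
\]
\end{theorem}

We explain the terms. The reduced $L^2$-homology $H^{(2)}_m(\overline X)$ is the
kernel of the combinatorial Laplacian on the cellular $L^2$-chains
$C^{(2)}_m(\overline X)$. Its von Neumann dimension is the $L^2$-Betti number
$b^{(2)}_m(\overline X)$. Poincar\'e duality, multiplied by $i$ if $m$ is odd,
defines a selfadjoint operator on $H^{(2)}_m(\overline X)$, the
\emph{$L^2$-intersection form}. The operators $h^\pm$ are its spectral
projections for the two open half lines. For even $m$ the number
$\tr_{\NG}(h^+)-\tr_{\NG}(h^-)$ is the $L^2$-signature. L\"uck and Schick
\cite{LS} prove, for every residually finite group and also for Poincar\'e
pairs, that each of these two traces is the limit of its normalized analogues
along a residual tower of finite coverings.

The \emph{symmetric signature} $\sigma(\overline X)$ is built from the whole
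chain complex of $\overline X$; see \eqref{defsigma}. It is much finer than the
$L^2$-signature, which is its trace. For a closed manifold $M$ it determines all
\emph{higher signatures}
\[
\sign_x(M,f)=\langle L(M)\cup f^*x,[M]\rangle,\qquad x\in H^*(B\Gamma;\Q).
\]
For general groups this information is lost in reduced $L^2$-homology. The
torus $T^{2m}$, for instance, has a non-zero higher signature, but its universal
covering has no $L^2$-homology. Theorem \ref{main} says that nothing is lost if
the group is hyperbolic. This leads to

\begin{theorem}\label{nonvanishing}
Let $M$ be a closed $2m$-dimensional manifold with a map
$f\colon M\to B\Gamma$. If some higher signature of $(M,f)$ is non-zero, then
$b^{(2)}_m(\overline M)>0$.

In particular, if $M$ is aspherical with hyperbolic fundamental group, for
example if $M$ has negative sectional curvature, then its universal covering
satisfies
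\[
b^{(2)}_m(\widetilde M)>0.
\]
\end{theorem}

In the second case $\widetilde M$ therefore carries an infinite-dimensional
space of square-integrable harmonic $m$-forms \cite{Dodziuk77}. If moreover
$\Gamma=\pi_1(M)$ has a descending sequence of normal subgroups $\Gamma_k$ of
finite index with trivial intersection, then L\"uck's approximation theorem
\cite{Lueck94} gives
\[
\lim_{k\to\infty}\frac{b_m(\widetilde M/\Gamma_k)}{[\Gamma:\Gamma_k]}>0.
\]

For a closed negatively curved manifold $M$, the conjecture of Dodziuk and
Singer \cite[Conjecture 11.1]{LueckBook} predicts that $b^{(2)}_p(\widetilde M)$
is zero for $2p\ne\dim M$ and positive for $2p=\dim M$. Theorem
\ref{nonvanishing} proves the second prediction. We do not address the first.
Wherever the first holds, we obtain the strict inequality $(-1)^m\chi(M)>0$
of Hopf's conjecture.

Positivity was known for locally symmetric spaces \cite{Dodziuk79,Borel}, for
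K\"ahler manifolds \cite{Gromov}, and under strong pinching of the curvature,
which keeps zero out of the spectrum in the other degrees (compare \cite{DX} and
\cite[Chapter 11]{LueckBook}). In general, index theory shows that zero belongs
to the spectrum of the Laplacian near the middle degree, see \cite{Lott}. That
argument cannot distinguish harmonic forms from continuous spectrum.

Our next application concerns cutting and pasting. Let $N_1$ and $N_2$ be
compact manifolds and let $\phi,\psi\colon\partial N_1\to\partial N_2$ be
orientation reversing diffeomorphisms. Put $M=N_1\cup_\phi N_2$ and
$M'=N_1\cup_\psi N_2$. We say that $(M,f)$ and $(M',f')$ are \emph{related by
cutting and pasting} if $f|_{N_i}$ and $f'|_{N_i}$ are homotopic for $i=1,2$.

\begin{theorem}\label{cutpaste}
Let $M$ be a closed even-dimensional manifold with a map
$f\colon M\to B\Gamma$.
\begin{enumerate}
\item If $(M',f')$ is related to $(M,f)$ by cutting and pasting, then both have
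the same higher signatures.
\item If $M$ fibers over the circle or has an open book decomposition, then all
higher signatures of $(M,f)$ vanish. In particular, $M$ has no map of non-zero
degree to a closed aspherical manifold with hyperbolic fundamental group.
\end{enumerate}
\end{theorem}

The question which higher signatures are cut-and-paste invariants goes back to
\cite{KKNO,Neumann}. Leichtnam, Lott and Piazza \cite{LLP} prove invariance for
hyperbolic and for virtually nilpotent groups, assuming a spectral gap in the
middle degree on the covering of the cutting hypersurface; see also \cite{LLK}.
Theorem \ref{cutpaste} removes this assumption for hyperbolic groups in even
dimensions. It fails for $\Z^2$, as the torus shows. It also fails in odd
dimensions, since hyperbolic $3$-manifolds can fiber over the circle.

All of this rests on the following result about group rings.

\begin{theorem}\label{kernel}
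Let $W\colon l^2(\Gamma)^l\to l^2(\Gamma)^n$ be given by a matrix over
$\C\Gamma$. Then the orthogonal projections onto $\ker W$ and onto the closure
of $\im W$ are matrices over $\Cr$.
\end{theorem}

If zero is isolated in the spectrum of $W^*W$, this holds for every group by
continuous functional calculus. That is the setting of the higher Kazhdan
projections of \cite{LNP}. For free groups the theorem follows from Linnell's
rationality criterion \cite{Linnell}.

The closest earlier work is the recent proof of the Atiyah conjecture for
torsion-free hyperbolic groups by Bunina, Miasnikov and Muliarchyk \cite{BMM}.
They construct an auxiliary operator with the same kernel as $W$ whose range
projection has rapidly decaying coefficients. This gives a projection over $\Cr$
which is \emph{equivalent over $\NG$} to the projection onto $(\ker W)^\perp$.
Such an equivalence preserves the trace, but it says nothing about classes in
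$K_0(\Cr)$, so we need the kernel projection itself. We use both of their main
tools, namely the maximization of a determinant (Lemma \ref{design}) and a
localization estimate (Lemma \ref{local}). We include proofs, because we need
these for more general subspaces and with uniform constants. The new analytic
steps are Lemma \ref{division} and Theorem \ref{stable}, which show that the
localization estimate applies to $W$ itself.

\medskip
\textbf{Organization of the paper:} Section \ref{sec:kernel} contains the proof
of Theorem \ref{kernel}. In Section \ref{sec:sign} we derive the results about
signatures.

\section{Projections onto kernels}\label{sec:kernel}

In this section we prove Theorem \ref{kernel}.

Fix a word length $\abs{\cdot}$ on $\Gamma$. We use the right invariant metric
$\abs{xy^{-1}}$ and the Gromov product
$(x|y)=\frac12(\abs x+\abs y-\abs{xy^{-1}})$. Hyperbolicity provides $\delta>0$
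with $(x|y)\ge\min\{(x|z),(z|y)\}-\delta$ for all $x,y,z$.

For a countable set $I$ put $l^2(\Gamma)^I=l^2(\Gamma\times I)$, with standard
basis $\delta_{x,j}$. Functions on $\Gamma$ act on this space by multiplication.
We write $\chi_Z$ for the characteristic function of $Z\subset\Gamma$, and
$\chi_r$ for that of the sphere $\{\abs x=r\}$. An operator
$K\colon l^2(\Gamma)^I\to l^2(\Gamma)^{I'}$ has blocks
$K(y,x)\colon l^2(I)\to l^2(I')$. It is \emph{equivariant} if it commutes with
right translations. Its blocks then have the form $K(yx^{-1})$, and we set
\[
\abs K_p^2=\sum_{g\in\Gamma}(1+\abs g)^{2p}\norm{K(g)}_\HS^2\qquad(p\ge0),
\]
where $\norm\cdot_\HS$ is the Hilbert--Schmidt norm. An equivariant orthogonal
projection $P$ satisfies $\abs P_0^2=\dim_{\NG}\im P$.

\subsection{Decay estimates}

Hyperbolicity enters through the next two standard lemmas; compare
\cite[Section 3]{BMM}.

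\begin{lemma}\label{basic}
Let $k\in l^2(\Gamma)$ and let $K$ be a block matrix with
$\norm{K(y,x)}_\HS\le k(yx^{-1})$ for all $x,y$. There are constants $C$ and
$C_\beta$, independent of $k$, $K$ and $r$, such that:
\begin{enumerate}
\item $\norm{K\chi_r}$ and $\norm{\chi_rK}$ are at most $C(1+r)\norm k$.
\item If $K(y,x)=0$ whenever $(x|y)>\beta$, then $\norm{K\chi_r}_\HS$ and
$\norm{\chi_rK}_\HS$ are at most $C_\beta\norm k$.
\item If $K$ is equivariant, then $\norm K\le C\abs K_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Haagerup inequality for hyperbolic groups (\cite{Harpe}, or
\cite[Lemma 3.1]{BMM}) states that $\norm{v*w}\le C(1+r)\norm v\norm w$ if one of
$v,w\in l^2(\Gamma)$ is supported on the sphere of radius $r$. Taking pointwise
norms gives (1) for $K\chi_r$, and taking adjoints gives it for $\chi_rK$.
Splitting $g\mapsto K(g)$ into spheres and applying the Cauchy--Schwarz
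inequality gives (3).

For (2), fix $g$ and consider the pairs with $yx^{-1}=g$, $\abs x=r$ and
$(x|y)\le\beta$. They satisfy $(x^{-1}|g)=r-(x|y)\ge r-\beta$. Hence any two of
the elements $x^{-1}$ have distance at most $2\beta+2\delta$, and the number of
these pairs is bounded in terms of $\beta$. Summing over $g$ bounds
$\norm{K\chi_r}_\HS$. The other bound follows by taking adjoints.
\end{proof}

\begin{lemma}\label{metric}
There are $t>0$ and a totally bounded metric $\rho$ on $\Gamma$ with
\[
\tfrac12e^{-2t(x|y)}\le\rho(x,y)\le e^{-2t(x|y)}\qquad\text{for }x\ne y.
\]
\end{lemma}

\begin{proof}
If $e^{2t\delta}\le\sqrt2$, the usual chain construction of a visual metric
yields these inequalities; see the proof of \cite[Lemma 3.2]{BMM}. Every point
lies within $\rho$-distance $e^{-2tr}$ of the finite set $\{\abs x\le r\}$.
\end{proof}

We fix $t$, $\rho$ and an integer $n\ge1$ for the rest of this section.

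\begin{definition}
Let $\E$ be the Hilbert space of all $u\in l^2(\Gamma)^n$ for which
$\norm u_\E=\norm{e^{t\abs\cdot}u}$ is finite. A \emph{system} is a countable
family $S=(u_j)_{j\in I}$ in $\E$ with
$\norm S_\E^2=\sum_j\norm{u_j}_\E^2<\infty$. We also write $S$ for the
equivariant operator
\[
S\colon l^2(\Gamma)^I\to l^2(\Gamma)^n,\qquad S\delta_{1,j}=u_j,
\]
which is bounded by Lemma \ref{basic}(3). The operator belonging to a single
vector $u$ is denoted by $\lambda(u)$. Let $P_S$ be the orthogonal projection
onto $(\ker S)^\perp$, and put
\[
\gen S=\E\cap\im S.
\]
\end{definition}

No closure is taken in the definition of $\gen S$. Every $n\times l$ matrix over
$\C\Gamma$ is a finite system.

The next lemma is the estimate of \cite[Sections 5 and 6]{BMM}.

\begin{lemma}\label{local}
Let $S$ be a system with $\norm S_\E\le\kappa$, and suppose that
\begin{equation}\label{hyp}
\norm{P_S\xi}\le\kappa\norm{S\xi}_\E\qquad\text{whenever }S\xi\in\E.
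\end{equation}
Then for each $p\ge0$ the number $\abs{P_S}_p$ is bounded by a constant which
depends only on $p$, $\kappa$, $n$ and the fixed data of $\Gamma$.
\end{lemma}

\begin{proof}
Write $P=P_S$, and let $C$ denote constants of the kind just described. The
polar decomposition of $S$ shows that $\abs P_0^2\le n$. So it suffices to prove
\begin{equation}\label{gain}
\abs P_{p+1/2}\le C(1+\abs P_p)
\end{equation}
under the assumption $\abs P_p<\infty$. Put $\omega(x)=(1+\abs x)^p$.

Let $U\subset\Gamma$ be non-empty. Let $f\colon\Gamma\to[0,1]$ be
$12$-Lipschitz for $\rho$, with $f(z)=0$ if $\rho(z,U)\le1/12$. We first show
that
\begin{equation}\label{key}
\norm{PfP\chi_U\omega}_\HS\le C(1+\abs P_p).
\end{equation}

Put $Z=\{z:\rho(z,U)\le1/24\}$ and $\beta=\ln(24)/(2t)$. By Lemma \ref{metric},
\begin{equation}\label{sep}
(y|z)\le\beta\ \text{ if }f(y)\ne0,\ z\in Z;\qquad
(x|z)\le\beta\ \text{ if }x\in U,\ z\notin Z.
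\end{equation}
The block matrix $N=e^{t\abs\cdot}(Sf-fS)$ has entries
$e^{t\abs y}(f(z)-f(y))S(yz^{-1})$. We have
$\abs y=\abs{yz^{-1}}-\abs z+2(y|z)$ and $\abs{f(z)-f(y)}\le12e^{-2t(y|z)}$.
Therefore
\[
\norm{N(y,z)}_\HS\le12e^{-t\abs z}k(yz^{-1}),\qquad
k(g)=e^{t\abs g}\norm{S(g)}_\HS,
\]
where $\norm k\le\kappa$. Lemma \ref{basic} and \eqref{sep} give
\begin{equation}\label{Nest}
\norm{N\chi_r}\le C(1+r)e^{-tr},\qquad\norm{N\chi_r\chi_Z}_\HS\le Ce^{-tr}.
\end{equation}
In particular $N$ is a bounded operator. Since $U\subset Z$, we also get
$\norm{N\chi_U\omega}_\HS\le C$.

Next consider the block matrix $G=P\chi_U\omega$. We always have
$\omega(x)\le\omega(z)\omega(zx^{-1})$. For $x\in U$ and $z\notin Z$ we even
have $\abs x\le\abs{zx^{-1}}+2\beta$, by \eqref{sep}. So Lemma \ref{basic} gives
\begin{equation}\label{Gest}
\norm{\chi_rG}\le C(1+r)^{p+1}\abs P_p,\qquad
\norm{\chi_r(1-\chi_Z)G}_\HS\le C\abs P_p.
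\end{equation}
On each basis vector we have
\[
NG=\sum_{r\ge0}\bigl((N\chi_r\chi_Z)(\chi_rG)+(N\chi_r)(\chi_r(1-\chi_Z)G)\bigr).
\]
In every product, \eqref{Nest} and \eqref{Gest} bound one factor in operator
norm and the other in Hilbert--Schmidt norm. Summing over $r$ yields
$\norm{NG}_\HS\le C\abs P_p$.

Now let $x\in U$ and $\xi=fP\delta_{x,j}$. From $SP=S$ and $f\delta_{x,j}=0$ we
get
\[
S\xi=(Sf-fS)(P-1)\delta_{x,j}.
\]
Thus $S\xi\in\E$, and \eqref{hyp} gives
$\norm{PfP\delta_{x,j}}\le\kappa\norm{N(P-1)\delta_{x,j}}$. Hence the left side
of \eqref{key} is at most $\kappa\norm{NG-N\chi_U\omega}_\HS$, and \eqref{key}
follows.

To deduce \eqref{gain}, partition $\Gamma$ into finitely many sets of
$\rho$-diameter at most $1/8$. Let $U$ and $V$ be two of these sets with
$\rho(U,V)\ge1/4$. Put
\[
f(z)=\min\{1,\max\{0,12\rho(z,U)-1\}\}.
\]
Then \eqref{key} applies to $(U,f)$ and to $(V,1-f)$. Since
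$P=PfP+P(1-f)P$ and both summands are selfadjoint, we obtain
\begin{equation}\label{rect}
\sum_{x\in U,\,y\in V}\min\{\omega(x),\omega(y)\}^2\,\norm{P(yx^{-1})}_\HS^2
\le C(1+\abs P_p)^2.
\end{equation}
Let $\abs g\ge2$. Cutting a geodesic word for $g$ gives at least $\abs g/3$
factorizations $g=yx^{-1}$ with $\abs x+\abs y=\abs g$ and
$\abs x,\abs y\ge\abs g/4$. For each of them $(x|y)=0$, so $\rho(x,y)\ge1/2$,
and $(x,y)$ lies in one of the finitely many sets $U\times V$ above. Moreover
$\min\{\omega(x),\omega(y)\}\ge4^{-p}\omega(g)$. Adding the inequalities
\eqref{rect} therefore gives
\[
\sum_{\abs g\ge2}\abs g\,\omega(g)^2\norm{P(g)}_\HS^2\le C(1+\abs P_p)^2.
\]
This implies \eqref{gain}.
\end{proof}

\subsection{Division}

It remains to show that every finite system satisfies \eqref{hyp}.

\begin{definition}
A linear subspace $J\subset\E$ is \emph{stable} if it is closed in $\E$ and
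$\gen S\subset J$ holds for every system $S$ in $J$. A system $S$ in $J$
\emph{generates} $J$ if $\gen S=J$.
\end{definition}

The space $\E$ is stable, and so is every intersection of stable subspaces.

The following argument is taken from \cite[Section 4]{BMM}. Its
finite-dimensional prototype is the theorem of Kiefer and Wolfowitz \cite{KW}.

\begin{lemma}\label{design}
Every stable subspace $J$ has a generating system.
\end{lemma}

\begin{proof}
Let $\mathcal A$ be the set of operators $SS^*$, where $S$ runs through the
systems in $J$ with $\norm S_\E\le1$. Rescaling and concatenating systems shows
that $\mathcal A$ is convex.

We claim that $\mathcal A$ is compact in norm. To $S=(u_j)$ assign the operator
$\mu=\sum_j\langle\cdot,u_j\rangle_\E\,u_j$ on $J$. The operators so obtained
are exactly the positive operators of trace at most one. They form a compact set
in the weak operator topology. Let $S_R$ arise from $S$ by deleting the blocks
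$S(g)$ with $\abs g>R$. Then $S_RS_R^*$ is a linear function of finitely many
matrix coefficients of $\mu$. By Lemma \ref{basic}(3) it converges in norm to
$SS^*$ as $R\to\infty$, uniformly in $S$. So $SS^*$ is a continuous function of
$\mu$, and the claim follows.

For $\epsilon>0$ let $A_\epsilon\in\mathcal A$ maximize
$A\mapsto\tr_{\NG}\ln(A+\epsilon)$. Differentiating along the segment from
$A_\epsilon$ to any $A'\in\mathcal A$ gives
$\tr_{\NG}((A_\epsilon+\epsilon)^{-1}(A'-A_\epsilon))\le0$. For
$\eta\ge\epsilon$ we conclude that
\[
\tr_{\NG}((A_\epsilon+\eta)^{-1}A')
\le\tr_{\NG}((A_\epsilon+\epsilon)^{-1}A_\epsilon)\le n.
\]
Let $A=SS^*\in\mathcal A$ be a limit point of the $A_\epsilon$ as
$\epsilon\to0$. Take $A'=\lambda(u)\lambda(u)^*$, where $u\in J$ and
$\norm u_\E\le1$. Then, for the $l^2$-inner product,
\[
\langle(A+\eta)^{-1}u,u\rangle\le n\qquad\text{for all }\eta>0.
\]
Hence $\xi_\eta=S^*(A+\eta)^{-1}u$ satisfies $\norm{\xi_\eta}^2\le n$ and
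$\norm{S\xi_\eta-u}^2\le\eta n$. A weak limit point $\xi$ of the $\xi_\eta$ as
$\eta\to0$ solves $S\xi=u$. Thus $J\subset\gen S$. The other inclusion holds by
stability.
\end{proof}

By definition, the elements of $J$ can be divided by a generating system with
quotients in $l^2$. We show next that the quotients can be taken to be bounded
operators.

\begin{lemma}\label{division}
Let $S=(u_j)_{j\in I}$ generate the stable subspace $J$.
\begin{enumerate}
\item $\abs{P_S}_p<\infty$ for all $p$.
\item Some finite subsystem of $S$ generates $J$.
\item There is $c>0$ such that for every $u\in J$ we have $\lambda(u)=SB$ for an
equivariant operator $B\colon l^2(\Gamma)\to l^2(\Gamma)^I$ with
$\norm B\le c\norm u_\E$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The map which sends $u\in J$ to its preimage in $(\ker S)^\perp$ has closed
graph. Since $J$ is complete, this map is bounded. So \eqref{hyp} holds for some
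$\kappa$, which we choose to be at least $\norm S_\E+1$. Now apply Lemma
\ref{local}.

(2) For finite $I_0\subset I$ let $\pi$ be the projection onto
$l^2(\Gamma)^{I_0}$. By (1) and dominated convergence, $\abs{P_S(1-\pi)}_2$ tends
to zero as $I_0$ exhausts $I$. By Lemma \ref{basic}(3) we can arrange that
$\norm{P_S(1-\pi)}<1$. Then $P_S\pi P_S$ is invertible on $\im P_S$. Hence
$S\pi=SP_S\pi$ has the same image as $S$.

(3) Let $u\in J$ with $\norm u_\E\le1$, and let $0<\epsilon\le1$. Form the system
$S'=(S,\epsilon u)$, and let $\iota$ be the inclusion of the additional summand
$l^2(\Gamma)$. Then $\norm{S'}_\E\le\kappa$. If $S'\xi\in\E$, then $S'\xi\in J$
by stability. So $S'\xi$ has a preimage under $S$, and hence under $S'$, of norm
at most $\kappa\norm{S'\xi}_\E$. As $P_{S'}\xi$ is the preimage of least norm,
$S'$ satisfies \eqref{hyp} with the same $\kappa$. Lemma \ref{local} therefore
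bounds $\abs{P_{S'}}_4$ independently of $u$ and $\epsilon$.

Put $Y=P_{S'}\iota$. Then $\abs Y_4\le\abs{P_{S'}}_4$, and \eqref{hyp} gives
$\abs Y_0=\norm{P_{S'}\iota\delta_1}\le\kappa\epsilon$. By Lemma \ref{basic}(3)
and the Cauchy--Schwarz inequality,
\[
\norm Y^2\le C^2\abs Y_2^2\le C^2\abs Y_0\abs Y_4.
\]
So we can fix $\epsilon$, independently of $u$, such that $\norm Y^2\le1/2$.

For $w\in l^2(\Gamma)^n$ the vector $S'^*w=(S^*w,\epsilon\lambda(u)^*w)$ is fixed
by $P_{S'}$. Thus $\epsilon\lambda(u)^*w=Y^*S'^*w$, and
\[
\epsilon^2\norm{\lambda(u)^*w}^2
\le\tfrac12\bigl(\norm{S^*w}^2+\epsilon^2\norm{\lambda(u)^*w}^2\bigr).
\]
This says that $\norm{\lambda(u)^*w}\le\epsilon^{-1}\norm{S^*w}$. Define $B^*$ on
the closure of $\im S^*$ by $B^*S^*w=\lambda(u)^*w$, and let it be zero on the
orthogonal complement. Then $B$ is equivariant, $SB=\lambda(u)$, and
$\norm B\le\epsilon^{-1}$.
\end{proof}

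\begin{theorem}\label{stable}
For every finite system $W$ the subspace $\gen W$ is stable.
\end{theorem}

\begin{proof}
Let $J$ be the smallest stable subspace which contains the members of $W$. We
have to show that $W$ generates $J$. Suppose that it does not.

Call a linear subspace of $J$ \emph{deficient} if it contains no finite system
which generates $J$. By Lemma \ref{division}(2), a deficient subspace contains
no generating system at all. The linear span of the members of $W$ is deficient,
because the image of a finite system in this span lies in $\im W$. The union of
a chain of deficient subspaces is deficient. By Zorn's lemma, the members of $W$
lie in a maximal deficient subspace $K$. We will show that $K$ is stable.

\emph{$K$ is closed.} By maximality it suffices to show that its closure in $\E$
is deficient. Suppose that a finite system $F=(f_1,\dots,f_r)$ in the closure
generates $J$. Let $c$ be the constant of Lemma \ref{division}(3) for $F$. Choose
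$F'=(f_1',\dots,f_r')$ in $K$ with $c\norm{F'-F}_\E<1$. Applying that lemma to
each $f_i'-f_i$, we get $F'=F(1+B)$ with $\norm B<1$. Hence $\im F'=\im F$, and
$F'$ generates $J$. This contradicts the choice of $K$.

\emph{If $G$ is a system in $K$, then $\gen G\subset K$.} It suffices to show
that $K+\gen G$ is deficient. Suppose that a finite system $F=(f_1,\dots,f_r)$
in $K+\gen G$ generates $J$. After adding finitely many elements of $K$ to $G$,
we can write $f_i=Gv_i$ with square-summable vectors $v_i$.

Let $u\in J$. Lemma \ref{division}(3), applied to $F$, gives
$u=\sum_i\lambda(f_i)B_i\delta_1$ with $B_i\in\NG$. Since $\NG$ acts in standard
form on $l^2(\Gamma)$ with trace vector $\delta_1$, there are bounded operators
$R_i$ in the von Neumann algebra of right translations with
$R_i\delta_1=B_i\delta_1$. Acting diagonally, they commute with all bounded
equivariant operators. Therefore
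\[
u=\sum_i\lambda(f_i)R_i\delta_1=\sum_iR_if_i=G\Bigl(\sum_iR_iv_i\Bigr).
\]
So $G$ generates $J$, again contradicting the choice of $K$.

Thus $K$ is stable, and $K=J$ by the minimality of $J$. But $J$ is not
deficient, by Lemma \ref{design}. This contradiction proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{kernel}]
By Theorem \ref{stable}, $W$ generates a stable subspace. Lemma
\ref{division}(1) gives $\abs{P_W}_2<\infty$. By Lemma \ref{basic}(3), $P_W$ is
the norm limit of its truncations, which are matrices over $\C\Gamma$. The same
holds for $P_{W^*}$. The two projections in the theorem are $1-P_W$ and
$P_{W^*}$.
\end{proof}

\begin{remark}
Theorem \ref{kernel} is false for $\Z^2$. After Fourier transformation, the
projection onto the kernel of the row $(z_1-1,\ z_2-1)$ is a function on the
torus which has no continuous extension to the point $(1,1)$.
\end{remark}

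\section{Higher signatures}\label{sec:sign}

\subsection{Algebraic version}

In this subsection we prove Theorem \ref{main}. We use the description of the
symmetric signature given by Higson and Roe \cite[Section 3]{HR1}.

\begin{definition}
A \emph{Poincar\'e complex over $\C\Gamma$} of dimension $2m$ consists of a
finitely generated based free $\C\Gamma$-chain complex
$C_*=\bigoplus_{p=0}^{2m}C_p$ with differential $b$, and of a $\C\Gamma$-map
$\Theta$ which sends $C_p$ to $C_{2m-p}$. We require that
\[
\Theta^*=\Theta,\qquad b\Theta+\Theta b^*=0,
\]
and that $\Theta$ is a chain homotopy equivalence from $(C_{2m-*},-b^*)$ to
$(C_*,b)$.
\end{definition}

The selfadjoint matrices $D_\pm=b+b^*\pm\Theta$ are then invertible over $\Cr$
\cite[Section 3]{HR1}. The symmetric signature is
\begin{equation}\label{defsigma}
\sigma(C_*,\Theta)=[\chi_{(0,\infty)}(D_+)]-[\chi_{(0,\infty)}(D_-)]\in K_0(\Cr).
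\end{equation}

For a $\Gamma$-covering $\overline X\to X$ of a $2m$-dimensional Poincar\'e
complex one takes $C_*=C_*(\overline X;\C)$. On $C_p$, the map $\Theta$ is
$i^{p(p-1)+m}$ times the symmetrized cap product with a fundamental cycle
\cite{HR2}. This defines $\sigma(\overline X)$, and the construction works for
any group of deck transformations. The compression of $\Theta$ to the harmonic
$m$-chains is the $L^2$-intersection form. So Theorem \ref{main} is a special
case of

\begin{theorem}\label{algebraic}
Let $(C_*,\Theta)$ be a Poincar\'e complex over $\C\Gamma$ of dimension $2m$.
Let $h_m$ be the projection onto $\ker b\cap\ker b^*\cap C^{(2)}_m$. Then
$h^\pm=\chi_{(0,\infty)}(\pm h_m\Theta h_m)$ are matrices over $\Cr$, and
\[
\sigma(C_*,\Theta)=[h^+]-[h^-].
\]
\end{theorem}

\begin{proof}
Let $\mathcal B$ be the $C^*$-algebra of operators on $\bigoplus_pC^{(2)}_p$
which are given by matrices over $\Cr$. Let $e$ and $e'$ be the projections onto
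the closures of $\im b$ and $\im b^*$, and put $h=1-e-e'$. By Theorem
\ref{kernel}, these three mutually orthogonal projections lie in $\mathcal B$.
The polar decomposition of $b$ shows that $\tr_{\NG}(e)=\tr_{\NG}(e')$.

The relation $\Theta b^*=-b\Theta$ implies $\Theta e'=e\Theta e'$. With respect
to the decomposition $1=e+h+e'$ we therefore have
\[
D_\pm=\begin{pmatrix}\pm\alpha&\pm\gamma&c_\pm\\
\pm\gamma^*&\pm q&0\\ c_\pm^*&0&0\end{pmatrix},
\]
where $\alpha=e\Theta e$, $\gamma=e\Theta h$, $q=h\Theta h$ and
$c_\pm=(b\pm\Theta)e'$. Since $D_\pm$ is invertible, the map
$c_\pm\colon\im e'\to\im e$ is bounded below. Its image is a closed invariant
subspace of $\im e$ of full von Neumann dimension, so $c_\pm$ is bijective. Its
inverse $(c_\pm^*c_\pm)^{-1}c_\pm^*$ and its polar part
$w_\pm=c_\pm(c_\pm^*c_\pm)^{-1/2}$ lie in $\mathcal B$.

Put $\nu_\pm=\pm c_\pm^{-1}(\alpha/2+\gamma)\in\mathcal B$. This operator maps
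$\im(e+h)$ to $\im e'$ and vanishes on $\im e'$. Hence $\nu_\pm^2=0$, and a
direct computation gives
\[
D_\pm=(1+\nu_\pm)^*D^0_\pm(1+\nu_\pm),\qquad
D^0_\pm=\begin{pmatrix}0&0&c_\pm\\0&\pm q&0\\c_\pm^*&0&0\end{pmatrix}.
\]
In particular $D^0_\pm$ is invertible, so $q$ is invertible in $h\mathcal Bh$.
Replacing $\nu_\pm$ by $s\nu_\pm$ for $0\le s\le1$ joins $D^0_\pm$ to $D_\pm$
through invertible selfadjoint elements of $\mathcal B$. So their positive
projections have the same class in $K_0(\Cr)$.

The positive projection of $c_\pm+c_\pm^*$ is $\frac12(e+e'+w_\pm+w_\pm^*)$.
It is equivalent to $e'$ by means of the partial isometry $(w_\pm+e')/\sqrt2$.
Thus $[\chi_{(0,\infty)}(D_\pm)]=[e']+[\chi_{(0,\infty)}(\pm q)]$, and
\[
\sigma(C_*,\Theta)=[\chi_{(0,\infty)}(q)]-[\chi_{(0,\infty)}(-q)].
\]

Finally, $h$ preserves degrees, so $h_m\in\mathcal B$. The operator $q$ is the
direct sum of $h_m\Theta h_m$ and an operator $q'$ on $\im(h-h_m)$. Both are
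invertible in their corners of $\mathcal B$, and hence $h^\pm\in\mathcal B$. The
operator $q'$ exchanges the degrees below $m$ with those above $m$. Conjugation
by the symmetry which is $1$ below degree $m$ and $-1$ above degree $m$
therefore turns $q'$ into $-q'$. So $q'$ contributes nothing to the last
formula, and the theorem follows.
\end{proof}

\begin{remark}
The $L^2$-signature is also defined for Poincar\'e pairs, but Theorem
\ref{main} does not extend to them. Attach a $2$-handle to $S^1\times D^3$ along
a null-homotopic curve so that the intersection form over $\Z[z,z^{-1}]$ is
$(z+z^{-1})$. Then $h^+$ is the characteristic function of a half circle, which
does not lie in $C^*_r\Z=C(S^1)$.
\end{remark}

\subsection{Geometric version}

We now prove Theorems \ref{nonvanishing} and \ref{cutpaste}. The link with
characteristic classes is the following known form of the Novikov conjecture for
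hyperbolic groups.

\begin{theorem}\label{novikov}
Let $M$ be a closed even-dimensional manifold with a map
$f\colon M\to B\Gamma$. If $\sigma(\overline M)=0$, then all higher signatures
of $(M,f)$ vanish.
\end{theorem}

\begin{proof}
Let $[D]\in K_0(M)$ be the class of the signature operator. The assembly map
$K_0(B\Gamma)\to K_0(\Cr)$ sends $f_*[D]$ to $\sigma(\overline M)$, by a theorem
of Mishchenko and Kasparov; see \cite{HR2}. This map is rationally injective for
hyperbolic groups \cite{CM,MY}. In each degree, the Chern character of $f_*[D]$
is a non-zero multiple of the corresponding component of $f_*(L(M)\cap[M])$. So
the latter class vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nonvanishing}]
Suppose that $b^{(2)}_m(\overline M)=0$. Then $h_m=0$, because the trace is
faithful. Theorem \ref{main} gives $\sigma(\overline M)=0$, and all higher
signatures vanish by Theorem \ref{novikov}.

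If $M$ is aspherical and $\Gamma=\pi_1(M)$, let $f$ be a homotopy equivalence.
Choose $x\in H^{2m}(B\Gamma;\Q)$ with $\langle f^*x,[M]\rangle=1$. Then
$\sign_x(M,f)=1$.
\end{proof}

The $\Gamma$-covering of a mapping torus can have $L^2$-homology, since the map
to the circle need not factor through $B\Gamma$. We remove this homology by
twisting with a flat line bundle.

\begin{lemma}\label{torus}
If a closed $2m$-dimensional manifold $T$ fibers over the circle, then
$\sigma(\overline T)=0$ for every map $f\colon T\to B\Gamma$.
\end{lemma}

\begin{proof}
We may assume that $T$ is connected. After lifting the fibration to a finite
covering of the circle, we may also assume that the fiber is connected. The map
$f$ and the fibration define a $(\Gamma\times\Z)$-covering $\widehat T\to T$.
L\"uck's theorem on mapping tori \cite[Theorem 1.39]{LueckBook} says that all
$L^2$-Betti numbers of a normal covering of $T$ vanish if the epimorphism
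$\pi_1(T)\to\Z$ factors through its group of deck transformations. It applies to
the components of $\widehat T$. Hence the $m$-th $L^2$-Betti number of
$\widehat T$ over $\Gamma\times\Z$ is zero.

For $z\in S^1$ consider the $*$-homomorphism $\C[\Gamma\times\Z]\to\C\Gamma$
which sends the generator of $\Z$ to $z$. It turns the chain complex of
$\widehat T$, with its duality map, into a Poincar\'e complex
$(C_*(z),\Theta(z))$ over $\C\Gamma$. For $z=1$ this is the complex of
$\overline T$. The invertible operators $D_\pm(z)$ depend continuously on $z$ in
norm. By \eqref{defsigma},
\[
\sigma(C_*(z),\Theta(z))=\sigma(\overline T)\qquad\text{for all }z\in S^1.
\]
Fourier transformation in the variable $\Z$ decomposes the Laplacian of
$\widehat T$ as the direct integral of the Laplacians of the $C_*(z)$. So
$\int_{S^1}b^{(2)}_m(C_*(z))\,dz=0$ for the Haar measure. Choose $z$ with
$b^{(2)}_m(C_*(z))=0$. Then $\sigma(C_*(z),\Theta(z))=0$ by Theorem
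\ref{algebraic}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cutpaste}]
Lemma \ref{torus} and Theorem \ref{novikov} prove the vanishing in (2) for
manifolds which fiber over the circle.

For (1) we recall the bordism of \cite[Chapter 1]{KKNO}. In $M$ and in $M'$
insert a collar $\partial N_1\times[0,1]$ between $N_1$ and $N_2$. Take
$M\times[0,1]$ and $(-M')\times[0,1]$. For $i=1,2$ join the two copies of
$N_i\times\{1\}$ by a cylinder $N_i\times[0,1]$, and smooth the corners. The
homotopies between $f|_{N_i}$ and $f'|_{N_i}$ extend $f$ and $f'$ to a map from
the resulting manifold to $B\Gamma$. The boundary of this manifold consists of
$M$, of $-M'$, and of four copies of $\partial N_1\times[0,1]$ glued cyclically.
The last part fibers over the circle, so its higher signatures vanish. Since
higher signatures are bordism invariants, (1) follows.

Now let $M$ be an open book with page $F$. Two pages cut $M$ into pieces $N_1$
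and $N_2$, both of which deformation retract onto their common page $F$.
Regluing them with trivial monodromy gives $M'=\partial(F\times D^2)$. Let $f'$
be the restriction to $M'$ of the composition of the projection
$F\times D^2\to F$ with $f|_F$. Since $f$ and $f'$ agree on $F$, their
restrictions to each $N_i$ are homotopic. The pair $(M',f')$ bounds, so (1) shows
that the higher signatures of $(M,f)$ vanish.

The last assertion of (2) holds because the degree of a map from $M$ to a closed
aspherical manifold of the same dimension is a higher signature.
\end{proof}

\begin{remark}
Theorem \ref{nonvanishing} also holds for closed topological manifolds. Indeed,
smooth and topological oriented bordism of $B\Gamma$ agree rationally
\cite{KS,FQ}, and $\sigma$ and the higher signatures are invariants of
topological bordism. So Theorem \ref{novikov} extends to topological manifolds,
while Theorem \ref{main} already covers them. In the statement about aspherical
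manifolds one can also drop orientability, by passing to the orientation
covering.
\end{remark}

\end{document}
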